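\documentclass{amsart}
\usepackage{amssymb,fullpage,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathrm M}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\bW}{\mathbf W}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Ad}{Ad}
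\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Expanding submanifolds in the space of lattices and the Khintchine--Groshev theorem for matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove both halves of the Khintchine--Groshev theorem on every connected analytic weakly non-planar submanifold of the space of $m$ by $n$ real matrices, for all $m$ and $n$. This is the class of manifolds for which Beresnevich, Kleinbock and Margulis proved extremality and proposed a Khintchine-type theory. The expanding translates of such a manifold need not equidistribute in the space of lattices. We show that they nevertheless become invariant, exponentially fast, under a unipotent group large enough to determine the frequency of short vectors.
\end{abstract}

\maketitle

\section{Introduction}

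\subsection{The Khintchine--Groshev theorem}
Let $m,n\geq1$, put $d=m+n$, and let $\|\cdot\|$ be the maximum norm. Let $\psi:\mathbb N\to(0,\infty)$ be non-increasing. A matrix $Y\in\M(m\times n,\R)$ is \emph{$\psi$-approximable} if for infinitely many $\bq\in\Z^n$ there is $\bp\in\Z^m$ with $\|Y\bq-\bp\|<\psi(\|\bq\|)$.

\begin{theorem}[Khintchine, Groshev]
Almost no matrix or almost every matrix is $\psi$-approximable, according as the following series converges or diverges:
\begin{equation}\label{series}
\sum_{k\geq1}k^{n-1}\psi(k)^m .
\end{equation}
\end{theorem}

Which submanifolds inherit this law? For nondegenerate manifolds with $m=1$ it was proved in \cite{BKM01,B02,BBKM}. For $n=1$, the divergence half on analytic manifolds is due to Beresnevich \cite{B12}, and the convergence half to Beresnevich and L.~Yang \cite{BY}; see \cite{BDY} for weights.

When $\min(m,n)>1$, the general results concern extremality, that is, the functions $\psi(k)=k^{-n/m-\epsilon}$ \cite{KMW,BKM15,ABRS}. A Khintchine-type theorem for linear forms that vary independently of one another is proved in \cite{BBB}. Beresnevich, Kleinbock and Margulis \cite{BKM15} introduced the following extension of nondegeneracy, showed that it implies extremality, and raised the problem of a Khintchine-type theory.

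\begin{definition}
Let $\mathcal U$ be a connected open subset of a Euclidean space. An analytic map $\varphi:\mathcal U\to\M(m\times n,\R)$ is \emph{weakly non-planar} if $\det(A_1\varphi(s)+A_2)\not\equiv0$ for all $A_1\in\M(n\times m,\R)$ and $A_2\in\M(n\times n,\R)$ such that $(A_1\,|\,A_2)$ has rank $n$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $\varphi$ be analytic and weakly non-planar. If \eqref{series} converges, then $\varphi(s)$ is $\psi$-approximable for almost no $s\in\mathcal U$. If \eqref{series} diverges, then $\varphi(s)$ is $\psi$-approximable for almost every $s\in\mathcal U$.
\end{theorem}

\begin{remark}
1. The dimension of $\mathcal U$ is arbitrary, so curves are included.

2. Weak non-planarity is used only through Proposition \ref{hull}. For the curves of square matrices considered by L.~Yang, the argument of \cite[\S4]{Y16} gives that proposition with $L=G$. So Theorem \ref{main} holds for those curves too.
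\end{remark}

\subsection{Expanding submanifolds in the space of lattices}
Let $G=\SL(d,\R)$ and $\Gamma=\SL(d,\Z)$, and let $X=G/\Gamma$ be the space of unimodular lattices. Put
\[
a_t=\begin{bmatrix}e^{nt/d}\mathrm I_m&\\&e^{-mt/d}\mathrm I_n\end{bmatrix},\qquad
u(Y)=\begin{bmatrix}\mathrm I_m&Y\\&\mathrm I_n\end{bmatrix},
\]
and let $P$ be the stabilizer of $0\times\R^n$ in $G$. Approximations to $Y$ correspond to short vectors of $a_tu(Y)\Z^d$.

Equidistribution of the translates $a_tu(\varphi(s))\Gamma$ was proved under various hypotheses by Shah \cite{Sh}, L.~Yang \cite{Y16} and P.~Yang \cite{PY}. These theorems give no rate, and a rate is needed for shrinking targets. Moreover, equidistribution fails for some weakly non-planar maps (Appendix \ref{app}). We prove the following substitute.

\begin{theorem}\label{invariance}
Let $\varphi$ be analytic and weakly non-planar. Almost every point of $\mathcal U$ is the centre of a ball $B$ with the following properties. On a neighbourhood of $\overline B$ there is an analytic factorization
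\begin{equation}\label{factor}
u(\varphi(s))=p(s)\,u(\zeta(s))\,g_*,\qquad p(s)\in P,\quad g_*\in G,
\end{equation}
where $\zeta$ takes values in a linear space $\fu$ of matrices with $\fu\bq=\R^m$ for every nonzero $\bq\in\R^n$. Put $y_t(s)=a_tu(\zeta(s))g_*\Gamma$. There is $\kappa>0$ such that
\begin{equation}\label{inv}
\Big|\int \big(f(s,u(Y)y_t(s))-f(s,y_t(s))\big)\,ds\Big|\ll e^{-\kappa r}
\end{equation}
whenever $0\leq r\leq t$, $Y\in\fu$, $\|Y\|\leq1$, and $f$ satisfies
\begin{equation}\label{test}
|f|\leq1,\qquad f(s,\cdot)=0\ \text{ for } s\notin B,\qquad
|f(s,y)-f(s',y')|\leq e^{t-r}|s-s'|+\dist(y,y').
\end{equation}
\end{theorem}

The plan is that of \cite{Y16}, which builds on Shah's work. One twists the translate so that its tangent direction becomes a fixed unipotent direction. Linearization turns each obstruction into a vector $v$ such that $u(\varphi(s))v$ has no expanding component, and one studies the weight zero component of $u(\varphi(s))v$. In \cite{Y16} this rules out all obstructions. Here it identifies a group $L$ that fixes all of them, and $\fu$ is the expanding part of its Lie algebra.

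\subsection{Effective results on unipotent flows}
We also need a quantitative replacement for Ratner's theorem \cite{Ra}. The theorems of \cite{LMW,Y25,LMWY,Lin} do not cover the flows that arise here, so we prove what is needed (Proposition \ref{key}).

Several ideas in that proof are borrowed. Polynomial drift comes from \cite{Ra,MT}, and the comparison of expanded orbits from \cite{BQ,EM}. The choice of a good scale is a form of the entropy decrement argument \cite{Tao}. The use of several scales in a closing argument appears in \cite{LMMSW}.

The remaining sections are arranged as follows.
\begin{enumerate}
\item Section 2 constructs $L$ and counts short vectors along $u(\fu)$.
\item Section 3 proves the estimate for unipotent orbits.
\item Section 4 combines it with linearization to prove Theorem \ref{invariance}.
\item Section 5 deduces Theorem \ref{main}.
\end{enumerate}

\begin{notation}
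Distances on $G$ and $X$ come from a right invariant Riemannian metric. The length of a shortest nonzero vector of $y\in X$ is $\sys(y)$. Representations are finite dimensional and carry Euclidean norms $|\cdot|$. In a representation $W$, the sum of the weight spaces not expanded by $a_t$, $t>0$, is $W^{\leq0}$. If $W_\Z$ is a $\Gamma$-invariant lattice and $y=g\Gamma$, then $yW_\Z$ means $gW_\Z$. A group is called simple if its real Lie algebra is simple. The positive constants $c,\kappa,C$ may change from line to line. They, and the implied constants, may depend on $\varphi$ and $B$.
\end{notation}

\section{Linear dynamics and short vectors}

\subsection{Preliminaries on the groups attached to $\varphi$}

\begin{proposition}\label{hull}
Near any $s_0\in\mathcal U$ there are a factorization \eqref{factor} and a connected simple subgroup $L\supset\{a_t\}$ such that $\zeta$ takes values in $\fu=\{Y:\log u(Y)\in\fl\}$, and:
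\begin{enumerate}[label=\textup{(\alph*)}]
\item if $w$ lies in a representation $W$ of $G$ and $u(\zeta(s))w\in W^{\leq0}$ for all $s$, then $L$ fixes $w$;
\item $L$ is irreducible on $\R^d$;
\item $\fu\bq=\R^m$ for all $\bq\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $E_s=u(\varphi(s))^{-1}(0\times\R^n)$. Weak non-planarity says that no $m$-dimensional subspace meets every $E_s$ nontrivially. By analyticity, each subspace $F$ then has $\dim(F\cap E_s)=\max(0,\dim F-m)$ for almost all $s$. Hence, for $0\neq F\neq\R^d$,
\begin{equation}\label{slope}
d\dim(F\cap E_s)<n\dim F\quad\text{for almost all }s.
\end{equation}
Call a vector $v$ in a representation $W$ \emph{admissible} if $u(\varphi(s))v\in W^{\leq0}$ for all $s$.

\emph{Step 1: admissible vectors have closed orbits.} This use of instability is due to P.~Yang \cite{PY}. Suppose the complex orbit of $v$ is not closed. Let $\Phi$ be an equivariant polynomial map whose coordinates generate the ideal of the closed orbit in its closure. For a cocharacter $\lambda$ such that $\lim_{z\to0}\lambda(z)v$ exists, let $\alpha(\lambda)\geq0$ be the least $\lambda$-weight in $\Phi(v)$. By Kempf's theorem \cite{Ke}, $\alpha(\lambda)/|\lambda|$ has a positive maximum. It is attained at a real cocharacter $\delta$, and at all conjugates of $\delta$ under its parabolic subgroup.

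Let $\lambda_s$ have weight $m$ on $E_s$ and weight $-n$ on $\R^m\times0$. It has a limit on $v$. Conjugating $\delta$ and $\lambda_s$ inside their own parabolic subgroups, we may place them in one torus. Then $\alpha(j\delta+\lambda_s)\geq j\alpha(\delta)$ for all $j\geq1$, so maximality forces $\langle\delta,\lambda_s\rangle\geq0$. But this pairing is a positive combination of the numbers
\[
\operatorname{tr}(\lambda_s|_F)=d\dim(F\cap E_s)-n\dim F,
\]
with $F$ in the flag of $\delta$. This contradicts \eqref{slope}. So the complex orbit is closed. It follows that $Gv$ is closed and that the stabilizer of $v$ is reductive.

\emph{Step 2: the factorization.} Among the admissible vectors of all representations, choose $v$ with stabilizer of least dimension. The weight zero component
\[
v_0=\lim_{t\to\infty}a_tu(\varphi(s_0))v
\]
lies in $Gv$. The identity component $S$ of its stabilizer contains $\{a_t\}$.

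Choose an $a_t$-invariant complement of $\operatorname{Lie}S$ in $\fg$. Points of $Gv$ near $v_0$ have the form $\exp(Z^+)\exp(Z^-)v_0$, with $Z^+$ in the expanding part and $Z^-$ in the non-expanding part of this complement. The expanding component of such a point is $Z^+v_0+o(|Z^+|)$. It vanishes only if $Z^+=0$.

Apply this to $a_tu(\varphi(s))v$ for one large $t$. We get $u(\varphi(s))v=p_1(s)v_0$ near $s_0$, with $p_1(s)\in P$ analytic. Put $g_*=p_1(s_0)^{-1}u(\varphi(s_0))$. Then $p_1(s)^{-1}u(\varphi(s))g_*^{-1}$ lies in $S$, near the identity. Writing it as an element of $P\cap S$ times an element $u(\zeta(s))$ of $S$ gives \eqref{factor}.

If $w$ is as in (a), then $(v,g_*^{-1}w)$ is admissible. By the choice of $v$, the group $S$ fixes $w$. Also $\zeta$ is weakly non-planar, since the subspaces attached to it are the $g_*E_s$.

\emph{Step 3: the group $L$.} Suppose a proper nonzero subspace is invariant under all $a_t$ and $u(\zeta(s))$. By \eqref{slope} for $\zeta$, its volume is expanded by $a_t$. So it has no invariant complement. Hence every reductive group containing these elements is irreducible.

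Let $L$ be the product of the simple factors of $S$ not centralized by $\{a_t\}$. It contains $u(\zeta(s))$. The generator of $\{a_t\}$ differs from an element of $\fl$ by a traceless central element of $\operatorname{Lie}S$ with real eigenvalues. That element is zero because $S$ is irreducible. Thus $a_t\in L$, and (b) follows.

Suppose $L$ were a product of two nontrivial normal subgroups. An irreducible constituent of $\mathbb C^d$ would be a tensor product in which the generator of $\{a_t\}$ has at least two real eigenvalues on each factor. It would then have at least three eigenvalues in all, which is false. So $L$ is simple.

Finally, if $\fu\bq\neq\R^m$, then $\fu\bq\times\R\bq$ has dimension at most $m$ and meets every $g_*E_s$. This is impossible, which proves (c).
\end{proof}

Fix $L$, $\fu$ and $\zeta$ from now on. Let $v^L$ be the $L$-equivariant projection of $v$ to the $L$-fixed vectors. By (a), analyticity and compactness of the unit sphere, for every ball $B$ in the domain of $\zeta$,
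\begin{equation}\label{expand}
\sup_{s\in B}|a_tu(\zeta(s))v|\gg |v^L|+e^{ct}|v-v^L|\qquad(t\geq0).
\end{equation}
If the weights of $a_t$ on the representation are integers, we may take $c=1$.

By (b), the commutant of $L$ is a division algebra, so the centralizer of $L$ in $G$ is compact. Let $\mathcal H$ be the set of connected simple subgroups of $G$ containing $L$. There are finitely many conjugacy classes of semisimple subalgebras of $\fg$, and of embeddings of $\fl$ into each of them \cite{Ri}. So $\mathcal H$ is finite up to conjugation by that compact centralizer. All constants below are therefore uniform in $H\in\mathcal H$.

We say that a rational subspace has \emph{complexity} $b\geq1$ if it has a basis of integer vectors of norm at most $e^b$.

\begin{lemma}\label{ideal}
Let $\fs\supset\fl$ be a subalgebra of $\fg$. The ideal $\fh$ of $\fs$ generated by $\fl$ is simple. If $\Ad(g^{-1})\fs$ is rational of complexity $b$, then $\Ad(g^{-1})\fh$ is rational of complexity $O(b)$.
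\end{lemma}

\begin{proof}
The algebra $\fs$ is irreducible on $\R^d$, hence reductive. The eigenvalue argument of Step 3 shows that $\fh$ is simple. The commutant of $\fh$ is a division algebra, so $[\fs,\fs]$ is $\fh$ or $\fh\oplus\mathfrak{su}(2)$.

In the second case the rational form of $[\fs,\fs]$ is not simple over $\mathbb Q$. Otherwise $\fh$ would be $\mathfrak{sl}(2,\R)$ or $\mathfrak{sl}(2,\mathbb C)$, whose irreducible real representations have commutative commutants. Hence $\Ad(g^{-1})\fh$ is rational.

The derived algebra and its centroid are computed by linear algebra. Its rational ideals are then found by factoring the minimal polynomial of a generator of the centroid. These operations increase heights at most polynomially.
\end{proof}

\begin{lemma}\label{rigid}
Let $\fs\subset\fg$ be a subalgebra, and let $\delta$ be the largest distance from a unit vector of $\fl$ to $\fs$. If $\delta$ is small enough, there is $w\in\fg$ with $|w|\ll\delta$ and $\fl\subset\Ad(\exp(-w))\fs$. The constants do not depend on $\fs$.
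\end{lemma}

\begin{proof}
It suffices to halve $\delta$ by a conjugation of size $O(\delta)$, and then iterate. If this were impossible, there would be counterexamples $\fs_i\to\fs\supset\fl$ with $\delta_i\to0$. Project $\fl$ to $\fs_i^\perp$ and divide by $\delta_i$. A subsequence of these maps converges to a map $\fl\to\fg/\fs$, which is a cocycle because each $\fs_i$ is a subalgebra. By Whitehead's lemma it has the form $Z\mapsto[Z,w_0]$. Then $\Ad(\exp\delta_iw_0)\fl$ is within $o(\delta_i)$ of $\fs_i$, a contradiction.
\end{proof}

\subsection{Short vectors along $u(\fu)$}

\begin{lemma}\label{count}
Let $Y$ be uniformly distributed in the unit ball of $\fu$. For $y\in X$, $\tau\geq0$ and $0<\rho\leq2$, put $\Pi(\rho)=\PP\{\sys(a_\tau u(Y)y)\leq\rho\}$. Then
\begin{equation}\label{upper}
\Pi(\rho)\ll\rho^d+(\rho/\sys y)^{d-1}e^{-\tau/2d}.
\end{equation}
There is $c_0>0$ such that $\Pi(\rho)\asymp\rho^d$ if $\tau$ is large and both $\rho$ and $\sys y$ are at least $e^{-c_0\tau}$.
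\end{lemma}

\begin{proof}
By Minkowski's second theorem, the number of nonzero vectors of $y$ of norm at most $R$ is
\begin{equation}\label{mink}
\ll R^d+(R/\sys y)^{d-1}.
\end{equation}
Put $\delta=\rho e^{-n\tau/d}$ and $R=\rho e^{m\tau/d}$. A vector $v=(\bp,\bq)\in y$ has $\|a_\tau u(Y)v\|\leq\rho$ exactly when $\|\bq\|\leq R$ and $\|\bp+Y\bq\|\leq\delta$. This forces $\|v\|\ll R$. By Proposition \ref{hull}(c), it has probability $\ll\min(1,(\delta/\|v\|)^m)$. Summing over the $O(1+\tau)$ dyadic ranges between $\delta$ and $R$ gives
\[
\Pi(\rho)\ll\delta^mR^n+(1+\tau)\,\delta^mR^{n-1}(\sys y)^{1-d}.
\]
This implies \eqref{upper}.

Under the extra hypotheses, $R$ is much larger than the covering radius of $y$. So there are $\gg R^d$ vectors with $R/2\leq\|\bq\|\leq R$ and $\|\bp\|\leq cR$. Each succeeds with probability $\gg(\delta/R)^m$. The expected number of nonzero vectors of norm at most $\rho$ is thus $\gg\rho^d$.

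If $\sys(a_\tau u(Y)y)\asymp2^{-i}\rho$, this number is $O(2^{i(d-1)})$ by \eqref{mink}. Only $O(\tau)$ values of $i\geq0$ occur. By \eqref{upper}, the values $i>i_0$ contribute $O(2^{-i_0}\rho^d)+o(\rho^d)$ to the expectation, if $c_0$ is small. Taking $i_0$ to be a large constant gives $\Pi(\rho)\gg\rho^d$.
\end{proof}

\subsection{Closed orbits}
Let $H\in\mathcal H$ and $x=g\Gamma$, with $g$ in a fixed compact set. We say that $Hx$ has complexity $b$ if $\Ad(g^{-1})\fh$ is rational of complexity $b$. By the theorem of Borel and Harish-Chandra, $Hx$ is then closed and carries an invariant probability measure $\mu$.

\begin{lemma}\label{sheet}
Let $Hx$ have complexity $b$. Suppose $y,g'y\in Hx$, $\sys y\geq e^{-\ell}$ with $\ell\geq0$, and $\dist(g',1)\leq e^{-C(b+\ell)}$. Then $g'\in H$. The volume of $Hx$ is at most $e^{O(b)}$.
\end{lemma}

\begin{proof}
By Chevalley's theorem there is a representation $W_1$, defined over $\mathbb Q$, in which each $H\in\mathcal H$ is the identity component of the group fixing $W_1^H$ pointwise. The space $g^{-1}W_1^H$ has complexity $O(b)$. So $W_1^H$ has a basis $w_i$ of norm $e^{O(b)}$ which lies in $yW_{1,\Z}$ for every $y\in Hx$. Nonzero vectors of $yW_{1,\Z}$ have norm $\gg e^{-O(\ell)}$. Hence $g'^{-1}w_i=w_i$ for all $i$, and $g'\in H$.

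Integrate \eqref{upper} against $\mu$ and let $\tau\to\infty$. This gives $\mu\{\sys\leq\rho\}\ll\rho^d$, so a fixed compact set carries half of $\mu$. It is covered by $e^{O(b)}$ balls, each meeting at most one local sheet of $Hx$.
\end{proof}

The stabilizer of $x$ in $H$ is a congruence lattice. We use the following consequence of property $(\tau)$.

\begin{theorem}[see \cite{Cl} and {\cite[\S6]{EMV}}]\label{gap}
There is $\kappa>0$ such that, uniformly over these orbits, for $h\in H$ and bounded Lipschitz functions $f_1,f_2$,
\[
\Big|\int f_1(y)f_2(hy)\,d\mu(y)-\mu(f_1)\mu(f_2)\Big|\ll\|h\|^{-\kappa}\|f_1\|_{\rm Lip}\|f_2\|_{\rm Lip}.
\]
\end{theorem}

Here $\|\cdot\|_{\rm Lip}$ includes the supremum norm. The usual statement has Sobolev norms, and this one follows from it by convolution.

\section{Unipotent orbits and the drift technique}

Fix a nonzero $N\in\fl$ with $N^2=0$, and put $u_r=\exp(rN)$. Complete $N$ to an $\mathfrak{sl}_2$-triple in $\fl$, and let $\{h_\sigma\}$ be generated by its semisimple element. Then $\fg=\bigoplus_{|i|\leq2}\fg_i$, where $\Ad h_\sigma=e^{i\sigma}$ on $\fg_i$, and $N\in\fg_2$.

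Let $\Delta(g)$ be the determinant of $\Ad g:\fg_{>0}\to\fg/\fg_{\leq0}\cong\fg_{>0}$. If $\Delta(g)\neq0$, then $g=q\,\pi(g)$ uniquely, with $q$ in the parabolic subgroup with Lie algebra $\fg_{\leq0}$ and $\pi(g)\in\exp\fg_{>0}$. For some $k_0$, the map $\Delta^{k_0}\log\pi$ is polynomial in $\Ad g$.

Let $W$ be the space of polynomials in $\Ad g$ of at most that degree, with $G$ acting by right translation. Let $G$ act on $\operatorname{End}W$ by left multiplication. Put
\[
\bW=\textstyle\bigwedge^\bullet\operatorname{End}W,\qquad M=3\dim\bW .
\]
These spaces have natural $\Gamma$-invariant lattices, and $a_t$ has integer weights on them.

\begin{definition}
A point $y\in Hx$ is \emph{$(\ell,T)$-Diophantine} if, for $0\leq\sigma\leq T$, the point $z=h_{-\sigma}y$ satisfies:
\begin{itemize}
\item $\sys z\geq e^{-\ell}$;
\item if $e^\ell\leq R\leq e^T$, and $w\in z\bW_\Z$ is not $H$-fixed and has $|w|\leq R$, then $|Nw|\geq R^{-M}$.
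\end{itemize}
\end{definition}

\begin{proposition}\label{key}
There are $\epsilon,C>0$ with the following property. Let $Hx$ have complexity $\epsilon T$, and let $y\in Hx$. Let $\varpi$ be the proportion of $r\in[0,e^{2T}]$ for which $u_ry$ is not $(\epsilon T,T)$-Diophantine. If $\|f\|_{\rm Lip}\leq1$ and $\mu(f)=0$, then
\[
\Big|e^{-2T}\int_0^{e^{2T}}f(u_ry)\,dr\Big|\leq C(e^{-\epsilon T}+\varpi).
\]
\end{proposition}

The proof occupies the rest of this section.

\subsection{Charged subgroups}
Suppose there is a sequence of counterexamples with $\epsilon\to0$ and $C\to\infty$. We omit the index, use $o(\cdot)$ along the sequence, and pass to subsequences freely. We may assume that $H$ is fixed and that the averages are positive. Rename $T$ as $T_0$, and put $\ell_0=\epsilon T_0$. Then $\ell_0\to\infty$ and $\ell_0=o(T_0)$.

Apply the rising sun lemma to $f(u_ry)-e^{-\ell_0}$. Then discard the non-Diophantine points and the last $e^{-\ell_0}$ fraction of the interval. We obtain a set $\cA$ of $(\ell_0,T_0)$-Diophantine points, occupying a proportion at least $e^{-\ell_0}$ of the orbit segment, such that
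\[
\frac1R\int_0^Rf(u_ry')\,dr\geq e^{-\ell_0}\qquad(y'\in\cA,\ 0<R\leq e^{T_0}).
\]
Let $\cA_\rho$ be the set of points of $Hx$ within distance $\rho$ of $\cA$. For $R=\rho^{-1/4}$, the inequality holds on $\cA_\rho$ up to an error $O(\rho^{1/2})$. Theorem \ref{gap} and Chebyshev's inequality give
\begin{equation}\label{small}
\mu(\cA_\rho)\ll e^{2\ell_0}\rho^\kappa\qquad(e^{-T_0}\leq\rho\leq e^{-3\ell_0}).
\end{equation}

Let $\fn=\fh_1\oplus\fh_2$ and $U=\exp\fn$. Let $Q\subset H$ be the parabolic subgroup with Lie algebra $\fh_{\leq0}$. We use $\log$ as coordinates on $U$. Choose the norm on $\fn$ so that $\fh_1\perp\fh_2$, $|N|=1$, and the gauge
\[
\langle\exp(Y_1+Y_2)\rangle=\max(|Y_1|,|Y_2|^{1/2})\qquad(Y_i\in\fh_i)
\]
is subadditive. For a connected subgroup $V\subset U$ put
\[
V[\sigma]=\{v\in V:\langle v\rangle\leq e^\sigma\},\qquad V_\sigma=h_{-\sigma}Vh_\sigma .
\]
Thus $V[\sigma]=h_\sigma V_\sigma[0]h_{-\sigma}$. The Haar measures of $V[\sigma]$ and $V[\sigma+1]$ are comparable, uniformly in $V$ and $\sigma$.

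\begin{definition}
A sequence of connected subgroups $\{u_r\}\subset V\subset U$ is \emph{charged} if there are $T\leq T_0$, $\delta>0$ and $y\in Hx$, with $\ell_0=o(T)$ and $T=o(\log\delta^{-1})$, such that
\[
E=\{v\in V[T]:vy\in\cA_\delta\}
\]
has density at least $e^{-o(T)}$ in $V[T]$.
\end{definition}

The group $\{u_r\}$ is charged. So the next two lemmas give a contradiction and prove Proposition \ref{key}.

\begin{lemma}\label{top}
$U$ is not charged.
\end{lemma}

\begin{lemma}\label{grow}
If $V\neq U$ is charged, there is a charged sequence of subgroups of dimension $\dim V+1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{top}]
Suppose $U$ is charged, and let $\rho=e^{-cT}$ with $c$ small. The set $h_{-T}Eh_T\subset U[0]$ has density $e^{-o(T)}$ in some ball of radius $\rho$. Thicken it by the $\rho$-ball of $Q$, which conjugation by $h_T$ does not expand. We get a ball of radius $O(\rho)$ in $Hx$, on which $\sys\gg e^{-\ell_0}$, and a proportion $e^{-o(T)}$ of which is mapped by $h_T$ into $\cA_{O(\rho)}$.

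Let $f_1,f_2$ be Lipschitz majorants, at scale $\rho$, of this ball and of $\cA_{O(\rho)}$. By Lemma \ref{sheet}, $\mu(f_1)\geq\rho^{O(1)}$. Theorem \ref{gap} now gives
\[
\mu(f_2)\geq e^{-o(T)}-e^{-\kappa T}\rho^{-O(1)}.
\]
This contradicts \eqref{small}.
\end{proof}

\subsection{Offsets between nearby orbits}
We turn to Lemma \ref{grow}. Choose $\ell\geq\ell_0$ with $\ell=o(T)$ and $|E|\geq e^{-\ell}|V[T]|$. Choose integers $K\to\infty$ with $2K^6\ell\leq T$, and put
\[
J=K^4,\qquad \nu=\frac{T}{2J}\geq K^2\ell,\qquad \eta=e^{-K\nu},\qquad \tau=(2D+2)\nu .
\]
Here $D$ is a degree bound, specified below, that depends only on $d$. The \emph{levels} are the numbers $\sigma=j\nu$ with $3K\leq j\leq J$.

The points of $h_{-\sigma}Ey$ satisfy the Diophantine inequalities for $R\leq e^T$, up to bounded factors. By Lemma \ref{sheet}, two of them at distance less than $\eta^{1/2}$ differ by a unique small element of $H$.

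Take an orthonormal weak Malcev basis of $\fn$ through $\fv_\tau$. It gives a polynomial map $\mathsf s:U\to U$ that selects one point from each coset $cV_\tau$, with $\mathsf s(1)=1$. Its degree and coefficients are bounded uniformly in $V$.

Fix a level $\sigma$ and write $[c]=h_{\tau-\sigma}ch_{\sigma-\tau}$. Note that $e^{\tau-\sigma}\leq\eta^2$. For $g=1+O(\eta)$ in $H$ and bounded $\omega\in V_\sigma$, there is a unique factorization
\begin{equation}\label{offset}
\omega g=q\,[c_g(\omega)]\,\bar\omega,\qquad q\in Q,\quad c_g(\omega)\in\mathsf s(U),\quad\bar\omega\in V_\sigma .
\end{equation}
Here $q=1+O(\eta)$. The \emph{offset}
\[
c_g(\omega)=\mathsf s\big(h_{\sigma-\tau}\,\pi(\omega g)\,h_{\tau-\sigma}\big)
\]
is a polynomial in $\omega$ divided by a power of $\Delta(\omega g)=1+O(\eta)$. Let $D$ bound the degrees of the numerator and the denominator.

We call $z$ and $gz$ \emph{$C$-close} at level $\sigma$ if $\dist(g,1)\leq C\eta$ and $|\log c_g|\leq C$ on $V_\sigma[0]$. \emph{Close} means $O(1)$-close. We also apply these words to $g$.

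\begin{lemma}\label{offsets}
Let $g$ and $g'$ be close. On bounded subsets of $V_\sigma$ the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $c_g$ is within $O(\eta)$ of a polynomial of bounded degree and coefficients. The map $\omega\mapsto\bar\omega$ is within $O(\eta)$ of the identity in $C^1$.
\item $c_{g'g^{-1}}=\mathsf s(c_{g'}c_g^{-1})+O(\eta)$.
\item $\dist([Y,\log c_g],\fv_\tau)\ll\eta^{1/8}|Y|$ for $Y\in\fv_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The numerator of $c_g$ is bounded on $V_\sigma[0]$, so its coefficients are bounded. The second assertion follows from $\bar\omega=[c_g(\omega)]^{-1}\pi(\omega g\omega^{-1})\,\omega$.

(ii) Given $\omega'$, choose $\omega=\omega'+O(\eta)$ so that $\omega g$ and $\omega'g'$ have the same last factor in \eqref{offset}. Write $q=[\tilde q]$, so that $\tilde q=1+O(\eta)$. Then
\[
\omega'g'g^{-1}=q'\,[c_{g'}(\omega')\,c_g(\omega)^{-1}\tilde q^{-1}]\,\omega .
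\]
Now factor the element in brackets in $QU$ and use (i).

(iii) Let $b=\exp Y$ with $|Y|\leq\eta^{-1/8}$, and write $c=c_g(\omega)$. Since $\Ad b$ has degree at most $4$ in $Y$, we have $b\tilde qb^{-1}=q_1c_1$, with $q_1\in Q$ and $c_1\in U$ both $1+O(\eta^{1/2})$. Hence $[b]\omega g=[q_1][c_1bc]\bar\omega$. The offset at $[b]\omega$ is bounded, so the coset
\[
c_1bc\,V_\tau=c_1c\,\exp([Y,\log c])\,V_\tau
\]
contains a bounded element. As $[Y,\log c]$ is central in $\fn$, it is within $O(1)$ of $\fv_\tau$. Linearity in $Y$ gives (iii).
\end{proof}

By (ii), closeness is symmetric and transitive up to constants. By (i) and (ii), the points close to a given point fall into $O(1)$ classes of mutually $1$-close points. A maximal net in $h_{-j\nu}Ey$ therefore gives a finite partition $\cP_j$ of $E$ with two properties:
\begin{itemize}
\item points in one atom are close at level $j\nu$;
\item a set of points that are mutually close at level $j\nu$ meets $O(1)$ atoms.
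\end{itemize}
Here and below, $v\in E$ is viewed at level $\sigma$ as the point $h_{-\sigma}vy$. Probabilities $\PP$ and entropies $\Ent$ refer to normalized Haar measure on $E$.

\subsection{Growth of entropy}

\begin{lemma}\label{closing}
$\Ent(\cP_{3K})\ll K\nu$ and $\Ent(\cP_J)\gg T$.
\end{lemma}

\begin{proof}
Points within $e^{-3\sigma}$ of each other are close at level $\sigma$. A covering argument gives the first bound.

For the second, let $\sigma=T/2$. Put $R_0=e^{cT}$ and $R_{i+1}=R_i^{C_1}$ for $0\leq i\leq\dim\operatorname{End}W$. The constant $C_1$ is chosen large, and then $c$ is chosen small. It suffices to show that no atom $E'$ of $\cP_J$ has $|E'|\geq|V[T]|/R_0$.

Suppose $E'$ is such an atom. For each $i$, cut the cosets of $\{u_r\}$ into intervals of length $e^{2\sigma}R_i$. Discard the intervals in which $E'$ has density less than a small multiple of $1/R_0$. Some $v\in E'$ survives for all $i$. For this $v$, the sets
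\[
I_i=\{|r|\leq R_i:u_{e^{2\sigma}r}\,v\in E'\}
\]
have measure $\gg R_i/R_0$. Write $z=h_{-\sigma}vy=g_0\Gamma$ with $\|g_0^{\pm1}\|\leq R_0$. For $r\in I_i$ we have $u_rz=g_rz$ with $g_r$ close. So $\gamma_r=g_r^{-1}u_r$ fixes $z$.

Let $\mathcal R_i\subset\operatorname{End}W$ be the unital algebra generated by the $\gamma_r$ with $r\in I_i$. It has a basis of words of bounded length. These words lie in the lattice $g_0(\operatorname{End}W_\Z)g_0^{-1}$ and have norm $R_i^{O(1)}$.

We claim that $\mathcal R_i$ does not contain the image of $H$. Consider the invariant subspace of those $F\in W$ with $F(qg)=\Delta(q)^{k_0}F(g)$ for all $q\in Q$. Give it the norm
\[
\|F\|_*=\sup_{V_\sigma[0]}|F|+e^{-\sigma/2}|F| .
\]
By \eqref{offset}, close elements have bounded operator norm for $\|\cdot\|_*$. Since $F$ restricts to a polynomial on $V_\sigma$, the element $u_r$ has operator norm $\ll(1+|r|)^{O(1)}$.

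If the claim failed, Cramer's rule would give every element of $U[0]$ operator norm $R_i^{O(1)}$. Take $F=\Delta^{k_0}\,\theta(\log\pi)$, where $\theta$ is a unit functional on $\fn$ that vanishes on $\fv_\sigma$, extended boundedly to $\fg_{>0}$. Then $\|F\|_*\ll e^{-\sigma/2}$, while some $U[0]$-translate of $F$ has norm $\gg1$. For small $c$ this is a contradiction, and the claim follows.

Choose $i$ with $\mathcal R_i=\mathcal R_{i+1}$. Multiply the basis words of $\mathcal R_i$ on the right by $g_0$, and let $w\in z\bW_\Z$ be their exterior product. Then $|w|\leq R_i^{O(1)}$. By the claim, $w$ is not $H$-fixed.

For $r\in I_{i+1}$, the element $\gamma_r$ preserves both $\mathcal R_ig_0$ and the lattice $g_0\operatorname{End}W_\Z$. So $\gamma_rw=\pm w$, and $|u_rw|=|g_rw|\ll|w|$. The Remez inequality for the polynomial $r\mapsto u_rw$ gives
\[
|Nw|\leq R_i^{O(1)}/R_{i+1}.
\]
The exponents $O(1)$ do not depend on $C_1$. For large $C_1$, this contradicts the Diophantine condition.
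\end{proof}

Next we single out points at which the position $vy$ is nearly independent of one block of digits of $v$. Let $\cD_j$, $0\leq j\leq J$, be nested partitions of $V$ into cubes for the metric $\langle v'v^{-1}\rangle$. A cube of $\cD_j$ has diameter at most $e^{j\nu}$ and measure $\asymp|V[j\nu]|$. Such cubes are built by grouping those of $\cD_{j-1}$ around a maximal $e^{j\nu-2}$-separated set.

Partition $Ey$ into $e^{O(K\nu)}$ sets of diameter at most $\eta$, and let $\xi(v)$ be the one containing $vy$. Put $j_0=\lfloor\sqrt K\rfloor$. Call $v\in E$ \emph{$j$-typical} if $E$ has density at least $e^{-\nu/K}$ in both $\cD_j(v)$ and $\cD_{j_0}(v)$, and
\begin{equation}\label{typical}
\PP\big(\xi(v)\mid\cD_{j-K}(v)\big)\leq e^{\nu/K}\,\PP\big(\xi(v)\mid\cD_j(v)\big).
\end{equation}
Call $v$ \emph{$j$-good} if at least half of $E\cap\cD_j(v)$ is $j$-typical.

The density conditions fail with probability $O(e^{\ell-\nu/K})=o(1)$. The logarithm of the ratio of the two probabilities in \eqref{typical} has mean $\Ent(\xi|\cD_j)-\Ent(\xi|\cD_{j-K})$, and its negative part has mean at most $1$. The sum of these entropy differences over $j$ is at most $K\Ent(\xi)=O(K^2\nu)$. Markov's inequality gives
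\begin{equation}\label{mostgood}
\sum_{j=3K}^J\PP(v\text{ is not $j$-good})\ll K^3+JK/\nu+o(J)=o(J).
\end{equation}

If $g$ is close, we call $gz$ \emph{parallel} to $z$ when $c_g$ varies by at most $e^{-2D\nu}$ on $V_\sigma[0]$.

\begin{lemma}\label{many}
For some $j$, an atom of $\cP_j$ contains a sequence of at least $e^{c\nu}$ $j$-good points, none of which is parallel at level $j\nu$ to an earlier one.
\end{lemma}

\begin{proof}
Let $I\geq1$ bound the lengths of all such sequences. Let $e^{\beta_j}$ be the Jacobian of $\Ad h_\nu$ on $\fv_{j\nu}$, so that $\beta_j=O(\nu)$. Fix $j<J$ and put $\sigma=j\nu$.

\emph{A lower bound.} Partition $V$ into cells which, at level $\sigma+\nu$, are comparable to balls of radius $\eta$ in $V_{\sigma+\nu}$. Each cell meets $O(1)$ atoms of $\cP_{j+1}$. At level $\sigma$, a cell has volume $\asymp e^{\beta_{j+1}}\eta^{\dim V}$ and diameter less than $\eta^{1/2}$. So an atom of $\cP_j$ occupies a fraction $O(e^{-\beta_{j+1}})$ of it. By Jensen's inequality, the mean of $-\log$ of the density of $E$ in a cell is at most $\ell+O(1)$. Hence
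\begin{equation}\label{lowerent}
\Ent(\cP_j|\cP_{j+1})\geq\beta_{j+1}-\ell-O(1).
\end{equation}

\emph{An upper bound.} Write the points of an atom of $\cP_j$ as $\exp(w)z$, with $w=\sum w_i$ and $|w|\ll\eta$. By \eqref{offset} with $\omega=u_r$,
\[
\Ad(u_r)w\in\fh_{\leq0}+\fv_\sigma+O(\eta^2)\qquad(0\leq r\leq1).
\]
Comparing coefficients of $r$, both $[N,w_{-1}+w_0]$ and $[N,[N,w_{-2}]]$ lie within $O(\eta^2)$ of $\fv_\sigma$.

Choose a maximal family of points $w$ whose components $w_{-1}$ are $\eta e^{-\nu}$-separated. Choose a maximal family of points $w'$ whose components $w'_{-2}$ are $\eta e^{-2\nu}$-separated. The maps $\operatorname{ad}N:\fh_{-1}\to\fh_1$ and $(\operatorname{ad}N)^2:\fh_{-2}\to\fh_2$ are bijective. So the vectors
\[
\eta^{-1}\Ad(h_\nu)\big([N,w_{-1}+w_0]+[N,[N,w'_{-2}]]\big),
\]
one for each pair $(w,w')$, are separated by a constant. They lie within $o(1)$ of the image under $\Ad h_\nu$ of a bounded ball of $\fv_\sigma$. Hence there are $O(e^{\beta_j})$ pairs. The atom thus splits into $O(e^{\beta_j})$ classes, in each of which any two points differ by some $g$ with $h_{-\nu}gh_\nu=1+O(\eta)$.

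Suppose also that $c_g$ varies by $O(e^{-2D\nu})$ on $V_\sigma[0]$. The offset at level $\sigma+\nu$ is $\omega\mapsto c_g(h_\nu\omega h_{-\nu})$. Its numerator, minus $c_g(1)$ times its denominator, is a polynomial of degree at most $D$. This polynomial is $O(e^{-2D\nu})$ on a ball of radius $e^{-2\nu}$, hence $O(1)$ on $V_{\sigma+\nu}[0]$. So the two points are close at level $\sigma+\nu$.

By Lemma \ref{offsets}(ii), the condition on $c_g$ holds for any two points parallel to a common point. So the good points of the atom meet $O(Ie^{\beta_j})$ atoms of $\cP_{j+1}$. By Lemma \ref{offsets}(i) and (ii), the whole atom meets $e^{O(\nu)}$ of them. Thus
\begin{equation}\label{upperent}
\Ent(\cP_{j+1}|\cP_j)\leq\beta_j+\log I+O(1)+O(\nu)\,\PP(\text{not $j$-good}).
\end{equation}

Subtract \eqref{lowerent} from \eqref{upperent} and sum over $j$. The terms $\beta_j$ telescope. By \eqref{mostgood},
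\[
\Ent(\cP_J)-\Ent(\cP_{3K})\leq J\log I+o(J\nu).
\]
Since $T=2J\nu$, Lemma \ref{closing} gives $\log I\gg\nu$.
\end{proof}

\subsection{The drift}

\begin{proof}[Proof of Lemma \ref{grow}]
Call a measure or a density \emph{large} if it is at least $e^{-O(\nu/K)}$.

\emph{Step 1: two orbits with many common times.} Let $v_1,v_2,\dots$ be given by Lemma \ref{many}, at level $\sigma=j\nu$. Write $h_{-\sigma}v_iy=g_iz$ with $g_i$ close. Consider the $\omega\in V_\sigma[0]$ for which $h_\sigma\omega h_{-\sigma}v_i$ is a typical point of $\cD_j(v_i)$. Let $\Omega_i\subset V_\sigma[1]$ be the set of the corresponding $\bar\omega$ in \eqref{offset} for $g_i$.

Each $\Omega_i$ has large measure, and there are at least $e^{c\nu}$ of them. By Cauchy--Schwarz, $\Omega_i\cap\Omega_{i'}$ has large measure for some $i<i'$. Let $\chi$ be a polynomial map of bounded degree within $O(\eta)$ of $c_{g_{i'}}c_{g_i}^{-1}$, and put $\hat\chi=h_\tau\chi h_{-\tau}$.

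Put $D_0=\cD_j(v_i)$. By \eqref{offset}, there is a set $E^*\subset D_0$ of typical points, of large density, with the following property. For each $v=h_\sigma\omega h_{-\sigma}v_i\in E^*$ there is a typical $v'$ such that
\begin{equation}\label{drift}
\dist(v'y,\hat\chi(\omega)\,vy)\leq\eta e^{O(\nu)}.
\end{equation}

\emph{Step 2: a common base point.} For a value $\xi_0$ of $\xi$, let $S(\xi_0)$ be the union of the cubes of $\cD_{j-K}$ that contain a point $v\in E^*$ with $\xi(v)=\xi_0$. By \eqref{typical},
\[
\PP(E^*|D_0)\leq e^{\nu/K}\sum_{\xi_0}\PP(\xi_0|D_0)\,\PP(S(\xi_0)|D_0).
\]
Since $E$ has large density in $D_0$, some $S(\xi_0)$ has large density in $D_0$. Fix $y_0\in\xi_0$, and let $\Omega\subset V_\sigma[0]$ be $S(\xi_0)$ in the coordinate $\omega$.

In this coordinate the cubes of $\cD_{j-K}$ have diameter $O(\eta)$. So by \eqref{drift}, for every $\omega\in\Omega$ the point $\hat\chi(\omega)y_0$ is within $\eta e^{O(\nu)}$ of $v'y$ for some typical $v'$. The set $E$ has large density in $\cD_{j_0}(v')$. Put $\varsigma=j_0\nu+1$. Elements of $V[\varsigma]$ have size $\eta^{-o(1)}$, and $\delta\leq\eta$. Therefore, for every $\omega\in\Omega$,
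\begin{equation}\label{patch}
\{v\in V[\varsigma]:v\hat\chi(\omega)y_0\in\cA_{\eta^\kappa}\}\quad\text{has large density in }V[\varsigma].
\end{equation}

\emph{Step 3: making $\hat\chi$ normalize $V$.} Identify the domain of $\chi$ isometrically with $\R^{\dim V}$. Consider pairs consisting of a subalgebra of $\fn$ of dimension $\dim V$ containing $N$, and a polynomial map to $U$ with bounded degree and coefficients. They form a compact semialgebraic set. On it, the condition that the map normalize the subalgebra is algebraic.

By Lemma \ref{offsets}(iii) and the {\L}ojasiewicz inequality, we can move $(\fv_\tau,\chi)$ by $O(\eta^\kappa)$ so that this condition holds exactly. We keep the names $V$, $\chi$ and $\hat\chi$. All elements in \eqref{patch} have size $\eta^{-o(1)}$, so \eqref{patch} persists with a smaller $\kappa$.

The two chosen points were not parallel. By Lemma \ref{offsets}(ii), the original map $\mathsf s\circ\chi$ varies by $\gg e^{-2D\nu}$. So for some coordinate, say the first, $\chi^{-1}\partial_1\chi$ is somewhere at distance $\gg e^{-2D\nu}$ from $\fv_\tau$. This survives the perturbation. Since $\chi$ is bounded and now normalizes $V_\tau$, the same holds for $(\partial_1\chi)\chi^{-1}$.

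Let $Z(\omega)$ be the component of $(\partial_1\hat\chi)\hat\chi^{-1}$ orthogonal to $\fv$. It is polynomial in $\omega$, and its values normalize $\fv$. By the choice of $\tau$, we have $\Lambda:=\sup|Z|\geq e^\nu$.

\emph{Step 4: straightening.} By the Remez inequality, $|Z|\geq\Lambda e^{-\nu/10}$ outside a set of measure $e^{-c\nu}$. Remove that set from $\Omega$. Then choose a segment of length $e^{-\nu/2}$, parallel to the first axis, in which $\Omega$ has large density. On this segment
\[
Z=\Lambda'\big(Z_0+O(e^{-2\nu/5})\big),\qquad\Lambda'\geq e^{9\nu/10},
\]
where $Z_0$ is a unit vector that is orthogonal to $\fv$ and normalizes it. Put
\[
V'=\exp(\R Z_0)V,\qquad T'=\nu/\sqrt K .
\]
Choose a subsegment $\omega(r)$, $0\leq r\leq e^{2T'}$, traversed at speed $1/\Lambda'$, in which $\Omega$ has large density.

Solve $k'k^{-1}=Z(\omega(r))/\Lambda'$ with $k(0)=1$. Then $k(r)$ normalizes $V$ and is within $e^{-\nu/3}$ of $\exp(rZ_0)$. The curves $k(r)$ and $\hat\chi(\omega(r))\hat\chi(\omega(0))^{-1}$ solve the same equation modulo $V$, and both have size $e^{O(\nu)}$. Since $\nu=o(\varsigma)$,
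\[
V[\varsigma]\,\hat\chi(\omega(r))\subset k(r)\,V[\varsigma+1]\,\hat\chi(\omega(0)),
\]
and the induced map on $V$ preserves Haar measure.

Put $y_1=\hat\chi(\omega(0))y_0$ and $S=\exp([0,e^{2T'}]Z_0)\,V[\varsigma+1]\subset V'$. By \eqref{patch}, the set of $v\in S$ with $vy_1\in\cA_{e^{-\nu/4}}$ has large density in $S$. Also $|V'[T']\,S|\ll|S|$. By Fubini's theorem there is $y_2\in V'y_1$ such that
\[
\{v\in V'[T']:vy_2\in\cA_{e^{-\nu/4}}\}
\]
has large density in $V'[T']$. Since $\ell_0\leq\nu/K=o(T')$ and $T'=o(\nu)$, the group $V'$ is charged.
\end{proof}

\section{Linearization and unipotent invariance}

The map $\zeta$ is not constant, so we may assume $\partial_1\zeta\not\equiv0$. The element $N_s=\log u(\partial_1\zeta(s))$ lies in $\fl$ and has square zero. The nilpotent orbits of $L$ are semialgebraic and finite in number. So near almost every point $s_0$ there is an analytic map $z(s)\in L$ with
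\[
\Ad(z(s))N_s=N:=N_{s_0}\neq0 .
\]
We use Section 3 with this $N$.

\begin{theorem}[{see \cite[Proposition 3.4 and Theorem 5.2]{KM}}]\label{KM}
Let $\mathcal F$ be a finite dimensional space of analytic functions near $s_0$, and let $k\geq1$. Every small enough ball $B'$ about $s_0$ has the following property, for some $\alpha>0$. Let $\Phi(s)$ be invertible linear maps between $k$-dimensional Euclidean spaces, with entries in $\mathcal F$. Let $\Lambda$ be a lattice and $0<c\leq1$. Suppose $\sup_{s\in B'}\operatorname{covol}(\Phi(s)\Lambda')\geq c$ for every nonzero subgroup $\Lambda'\subset\Lambda$. Then, uniformly in $\Phi$ and $\Lambda$,
\[
|\{s\in B':\Phi(s)\Lambda\text{ has a nonzero vector shorter than }\rho\}|\ll(\rho/c)^\alpha .
\]
\end{theorem}

Fix $B$ about $s_0$ so small that $2B$ serves as $B'$ in the applications below. Let $x=g\Gamma$ with $g$ in a fixed compact set, and put $x_t(s)=a_tu(\zeta(s))x$. By \eqref{expand} for $\bigwedge^\bullet\R^d$ and Theorem \ref{KM},
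\begin{equation}\label{nondiv}
|\{s\in2B:\sys(h_{-\sigma}z(s)x_t(s))<\rho\}|\ll\rho^\alpha\qquad(0\leq\sigma\leq t/C).
\end{equation}

\begin{proposition}\label{dichotomy}
Let $Hx$ have complexity $b$, and let $Cb\leq\ell\leq T\leq t/C$ with $C$ a large constant. Then one of the following holds.
\begin{enumerate}[label=\textbf{S.\arabic*}]
\item\label{S1} For all $s\in2B$ outside a set of measure $O(Te^{-\alpha\ell})$, every point of $Hx$ within $e^{-CT}$ of $z(s)x_t(s)$ is $(\ell,T)$-Diophantine.
\item\label{S2} $x=\exp(w)x'$ with $|w|\leq e^{-t+O(T)}$, where $H'x'$ has complexity $O(T)$ for some $H'\in\mathcal H$ with $\dim H'<\dim H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bW'$ be the $H$-invariant complement of $\bW^H$, and let $\Lambda=\bW'\cap x\bW_\Z$. Both summands are rational with respect to $x\bW_\Z$, of complexity $O(b)$. So the projection to $\bW'$, multiplied by an integer of size $e^{O(b)}$, maps $x\bW_\Z$ into $\Lambda$.

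For $e^\ell\leq R\leq e^T$, give $\bW'$ the Euclidean norm
\[
|w|_R^2=R^{-6}|w|^2+R^{2M-4}|Nw|^2 .
\]
(Adjoining a derivative in this way is a device from \cite{BKM01}.) Put $\Phi_\sigma(s)=h_{-\sigma}z(s)a_tu(\zeta(s))\in L$.

Suppose a point of $Hx$ within $e^{-CT}$ of $z(s)x_t(s)$ violates the second Diophantine inequality. Then $\Phi_\sigma(s)\Lambda$ contains a nonzero $w$ with $|w|_R\ll1/R$, for some integer $\sigma\in[0,T]$ and some $R=e^{\ell+i}\leq e^T$ with $i\geq0$ an integer. If Theorem \ref{KM} applies to all these $\sigma$ and $R$ with a uniform $c$, we sum its bounds and use \eqref{nondiv}. This gives \ref{S1}.

So let $\Lambda'\subset\Lambda$ have rank $k$, and let $v$ be the exterior product of a basis. Suppose first that $v$ is $H$-fixed. Then $\Lambda'$ spans an $H$-module without fixed vectors. Since $H$ is simple, $N$ is nonzero on it. By compactness of the set of submodules, $N$ has norm $\gg1$ there. The covolume of $\Phi_\sigma(s)\Lambda'$ is therefore $\gg R^{M-2}R^{-3(k-1)}|v|\gg1$.

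Suppose next that $v$ is not $H$-fixed. The covolume is at least $e^{-O(T)}|a_tu(\zeta(s))v|$. If it is less than $1$ throughout $2B$, then \eqref{expand}, with integer weights, gives
\[
|v|\leq e^{O(T)},\qquad|v-v^L|\leq e^{-t+O(T)} .
\]
Let $\fs\subsetneq\fh$ be the kernel of $Z\mapsto Zv$. In suitable bases this map is an integer matrix of size $e^{O(T)}$. So $\Ad(g^{-1})\fs$ has complexity $O(T)$, and $\dist(Z,\fs)\leq e^{O(T)}|Zv|$ for $Z\in\fh$. In particular, unit vectors of $\fl$ are within $e^{-t+O(T)}$ of $\fs$.

Lemma \ref{rigid} now gives $w$. Lemma \ref{ideal}, applied to $\Ad(\exp(-w))\fs$, gives $H'$. Thus \ref{S2} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariance}]
Put $F(s,y)=f(s,u(Y)y)-f(s,y)$. We prove the following by induction on $\dim H$, for $H\in\mathcal H$ and for every compact set of base points. There are $C_H,\kappa_H>0$ such that, if $Hx$ has complexity $b$ and $f$ satisfies \eqref{test}, then
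\begin{equation}\label{induct}
\Big|\int F(s,x_t(s))\,ds\Big|\ll e^{C_Hb-\kappa_Hr}.
\end{equation}
The theorem is the case $H=G$, $x=g_*\Gamma$.

Put $T=cr$ with $c$ small, and $\ell=\epsilon T$ with $\epsilon$ from Proposition \ref{key}. We may assume $Cb\leq\ell$, since otherwise \eqref{induct} is trivial for suitable $C_H,\kappa_H$. Apply Proposition \ref{dichotomy}. When $H=L$, only \ref{S1} can occur, which starts the induction.

\emph{Case \ref{S1}.} For $0\leq\rho\leq e^{2T}$, let $s_\rho$ be $s$ shifted by $\rho e^{-t}$ in the first coordinate. By Taylor's formula,
\[
\dist\big(z(s_\rho)x_t(s_\rho),\,u_\rho z(s)x_t(s)\big)\ll e^{O(T)-t}.
\]
Substitute $s_\rho$ for $s$ and average over $\rho$. Up to an error $O(e^{O(T)-r})$, the integral in \eqref{induct} equals
\[
\int_B e^{-2T}\int_0^{e^{2T}}F\big(s,z(s)^{-1}u_\rho z(s)x_t(s)\big)\,d\rho\,ds .
\]
For each $s$, the function $F(s,z(s)^{-1}\,\cdot\,)$ has bounded Lipschitz norm. It has $\mu$-mean zero, because $u(Y)$ and $z(s)$ lie in $H$. By \ref{S1}, the proportion $\varpi(s)$ of non-Diophantine points on the inner orbit satisfies $\int_B\varpi\ll Te^{-\alpha\ell}$. Proposition \ref{key} gives \eqref{induct}.

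\emph{Case \ref{S2}.} Put $x'_t(s)=a_tu(\zeta(s))x'$. The vector $\Ad(a_tu(\zeta(s)))w$ equals $\log u(Y_1(s))+O(|w|)$, where $Y_1$ and its first derivatives are at most $e^{O(T)}$. Hence
\[
\dist\big(x_t(s),\,u(Y_1(s))x'_t(s)\big)\leq e^{-t+O(T)}.
\]
The displacement $u(Y_1(s))$ may be large, but it commutes with $u(Y)$. The function
\[
\tilde f(s,y)=e^{-CT}f\big(s,u(Y_1(s))y\big)
\]
satisfies \eqref{test} if $C$ is large. Apply the induction hypothesis to $\tilde f$ and $H'x'$, with a slightly larger compact set. The integral in \eqref{induct} is then $\ll e^{O(T)}(e^{-\kappa_{H'}r}+e^{-t})$. This proves \eqref{induct} if $c$ is small.
\end{proof}

\section{Conclusion}

We now prove Theorem \ref{main}. It suffices to work in a ball $B$ given by Theorem \ref{invariance}. Since $\log\sys$ is Lipschitz, there are functions $\chi_\rho$ on $X$, with uniformly bounded Lipschitz norms, such that
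\[
1_{\{\sys\leq\rho\}}\leq\chi_\rho\leq1_{\{\sys\leq2\rho\}} .
\]

\begin{lemma}\label{first}
Let $0<\theta<1$. Let $w$ take values in $[0,1]$, vanish outside $B$, and have Lipschitz constant $O(e^{(1-\theta)t})$. For $t^{-2}\leq\rho\leq1$, the integral $\int w(s)\chi_\rho(y_t(s))\,ds$ lies between $c\rho^d\int w$ and $C\rho^d\int w$, up to an error $O(e^{-\kappa t})$. The constants $c,C$ do not depend on $w$ or $\theta$.
\end{lemma}

\begin{proof}
Let $\tau$ be a small multiple of $\theta t$. Apply Theorem \ref{invariance} at time $t-\tau$ to a multiple of $e^{-\tau}w(s)\chi_\rho(a_\tau y)$, and average over $Y$. With an exponentially small error, this replaces $\chi_\rho(y_t(s))$ by the mean of $\chi_\rho(a_\tau u(Y)y_{t-\tau}(s))$. By \eqref{nondiv}, $\sys y_{t-\tau}(s)\geq e^{-c_0\tau}$ outside an exponentially small set. Now use Lemma \ref{count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
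If $\psi$ does not tend to zero, every matrix is $\psi$-approximable by Dirichlet's theorem. So assume $\psi\to0$. Define $t_j$ and $\rho_j$ by
\[
e^{t_j}=2^j/\psi(2^j),\qquad\rho_j^d=2^{jn}\psi(2^j)^m .
\]
Then $t_{j+1}-t_j\geq\log2$, and $\sum\rho_j^d$ converges if and only if \eqref{series} does. The map $a_{t_j}$ sends the box $\{\|\bp\|<\psi(2^j),\ \|\bq\|<2^j\}$ to the cube of radius $\rho_j$. By \eqref{factor},
\[
\sys\big(a_tu(\varphi(s))\Z^d\big)\asymp\sys y_t(s)\qquad(t\geq0).
\]

\emph{Convergence.} If $\varphi(s)$ is $\psi$-approximable, then $\sys y_{t_j}(s)\leq C\max(\rho_j,1/j)$ for infinitely many $j$. By Lemma \ref{first}, on any compact subset of $B$ these events have measure $\ll\rho_j^d+j^{-d}$. The Borel--Cantelli lemma finishes this case.

\emph{Divergence.} Keep only the indices with $\rho_j\geq1/j$, and put $\varepsilon_j=c_1\min(\rho_j,1)$ with $c_1$ small. The series $\sum\varepsilon_j^d$ still diverges. If $\sys y_{t_j}(s)\leq\varepsilon_j$ for infinitely many $j$, then $\varphi(s)$ is $\psi$-approximable. Indeed, either infinitely many different $\bq$ occur, or $\varphi(s)\bq\in\Z^m$ for some $\bq\neq0$, and then all multiples of $\bq$ are solutions.

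Fix a nonzero Lipschitz function $w$ with values in $[0,1]$ and support in $B$. Put
\[
F_j=\chi_{\varepsilon_j/2}-\chi_{c_2\varepsilon_j},\qquad X_j(s)=F_j(y_{t_j}(s)),
\]
with $c_2$ small. Then $0\leq F_j\leq1$, and $F_j$ is supported where $c_2\varepsilon_j\leq\sys\leq\varepsilon_j$. After dropping finitely many $j$, Lemma \ref{first} gives
\begin{equation}\label{moment1}
\int wX_j\asymp\varepsilon_j^d\int w .
\end{equation}
We claim that for $i<j$ and $\tau=t_j-t_i$,
\begin{equation}\label{moment2}
\int wX_iX_j\leq C\Big(\varepsilon_i^d\varepsilon_j^d+(\varepsilon_i^d+\varepsilon_j^d)e^{-\tau/2d}\Big)\int w+O_w(e^{-\kappa t_j}).
\end{equation}

Fix a small $\theta>0$. If $\tau\geq\theta t_j$, apply Lemma \ref{first} at time $t_j$ with the weight $wX_i$, whose Lipschitz constant is $O_w(e^{t_i})$. This gives \eqref{moment2}.

If $\tau<\theta t_j$, apply Theorem \ref{invariance} at time $t_i$ to a multiple of $e^{-\tau}w(s)F_i(y)F_j(a_\tau y)$. With an exponentially small error, we may replace $X_iX_j$ by the mean over $Y$ of
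\[
F_i(u(Y)y)\,F_j(a_\tau u(Y)y),\qquad y=y_{t_i}(s).
\]
This mean vanishes unless $\sys y\asymp\varepsilon_i$. By Lemma \ref{first}, that event has $w$-measure $\ll\varepsilon_i^d\int w$. On it, \eqref{upper} bounds the mean by a constant times
\[
\varepsilon_j^d+(\varepsilon_j/\varepsilon_i)^{d-1}e^{-\tau/2d}.
\]
Since $\varepsilon_i\varepsilon_j^{d-1}\leq\varepsilon_i^d+\varepsilon_j^d$, the claim follows.

Let $S_k=\sum_{j\leq k}\varepsilon_j^d$, which tends to infinity. By \eqref{moment1} and \eqref{moment2},
\[
\int w\sum_{j\leq k}X_j\geq cS_k\int w,\qquad
\int w\Big(\sum_{j\leq k}X_j\Big)^2\leq C(S_k^2+S_k)\int w+O_w(1).
\]
By the Paley--Zygmund inequality, the set where $\sum_jX_j=\infty$ has $w$-measure at least $c\int w$. The constant $c$ does not depend on $w$. By the Lebesgue density theorem, this set has full measure in $B$.
\end{proof}

\appendix
\section{Relation between weak non-planarity and equidistribution}\label{app}

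For $\theta\in\R$ consider the curve
\[
\varphi_\theta(s)=\begin{bmatrix}s&s^2+\theta\\ s^2&s^4\end{bmatrix}.
\]
On $\varphi_0$, the only linear relation among $1$, the four entries and the determinant is $y_{12}=y_{21}$. In Pl\"ucker coordinates this relation is a symplectic form on $\R^4$. A relation $\det(A_1Y+A_2)=0$ is a decomposable $2$-form. So $\varphi_0$ is weakly non-planar, and so is each of its translates $\varphi_\theta$.

The points $a_tu(\varphi_\theta(s))\Gamma$ all lie on one orbit of $\mathrm{Sp}(4,\R)$. If $\theta$ is rational, that orbit is closed, and the translates do not equidistribute in $X$. If $\theta$ is extremely well approximable by rationals, they follow one closed orbit after another. The passages between these orbits are handled by Case \ref{S2} above. Theorem \ref{main} holds for every $\theta$.

\end{document}
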